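\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wt}{\widetilde}

\title[Stability thresholds for the beta-plane equation]{Regularity and Localization Thresholds for the Stability of the Beta-Plane Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how smooth and how localized a small perturbation of the rest state must be in order to remain small under the inviscid $\beta$-plane equation. Let the initial vorticity have $s$ derivatives and a spatial weight of order $a$ in $L^2$. If $s>5/2$ and $(2s-3)(2a-1)>2$, we prove that small solutions are bounded in $H^s$ uniformly in time and scatter in $H^s$. If $s>3$ and $a>1$ they decay at the linear rate $|t|^{-1}$. Conversely, if $s\le 5/2$ or $a\le 1/2$, arbitrarily small data can become arbitrarily large. Each of the two thresholds is therefore optimal, and for $a\ge1$ the answer is complete. The proof controls the velocity gradient along slowly moving curves, and uses bilinear estimates which improve when one of the waves is localized.
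\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Large scale flows on a rotating planet are often modeled by a two-dimensional ideal fluid whose Coriolis parameter is an affine function of the latitude \cite{Ped}. Once the slope is normalized, the vorticity $\omega:\R\times\R^2\to\R$ solves the \emph{$\beta$-plane equation}
\begin{equation}\label{eq:beta}
\partial_t\omega+u\cdot\nabla\omega=L\omega,\qquad L:=\partial_1\Delta^{-1},\qquad u=\nabla^\perp(-\Delta)^{-1}\omega,\qquad \omega(0)=\omega_0,
\end{equation}
where $\nabla^\perp=(\partial_2,-\partial_1)$. As for the Euler equation, data with $u_0\in H^\infty$ give rise to unique global solutions with $u\in C(\R;H^\infty)$; see the appendix of \cite{EW}. Localized solutions of the linearized equation decay like $|t|^{-1}$. This rate just fails to be integrable, and the nonlinearity is quadratic and quasilinear.

Elgindi and Widmayer \cite{EW} proved that solutions of size $\e$ decay on time scales $\e^{-M}$, for any $M$. Pusateri and Widmayer \cite{PW} then obtained global decay and scattering, and to our knowledge theirs is the best result available. It requires a weight of order larger than one and at least $42\,000$ derivatives (the authors expected that $10$ to $100$ would do), and it allows the top Sobolev norm to grow like $|t|^{C\e}$. For the viscous problem and for the forced periodic problem see \cite{Yo} and \cite{FFM}.

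\subsection{Main Results}
We measure the data in
\[
\|g\|_{H^{s,a}}:=\|\ip{x}^a\ip{\nabla}^s g\|_{L^2(\R^2)},\qquad \ip{x}=(1+|x|^2)^{1/2}.
\]

\begin{thm}\label{thm:intro}
Assume that
\begin{equation}\label{eq:range}
s>5/2\qquad\text{and}\qquad (2s-3)(2a-1)>2.
\end{equation}
If $\e:=\|\omega_0\|_{H^{s,a}}$ is small enough, then \eqref{eq:beta} has a unique global solution, and
\[
\|\omega(t)\|_{H^s}\lesssim\e,\qquad \|\omega(t)\|_{L^\infty}\lesssim\e\ip{t}^{-1/2},\qquad t\in\R.
\]
The profile $e^{-tL}\omega(t)$ converges in $H^s$ as $t\to\pm\infty$. If $s>3$ and $a>1$, then moreover $\|\omega(t)\|_{L^\infty}\lesssim\e\ip{t}^{-1}$.
\end{thm}

Condition \eqref{eq:range} holds for all $s>5/2$ when $a\geq1$, and for $s>\frac32+\frac1{2a-1}$ when $\frac12<a<1$. Neither $5/2$ nor $1/2$ can be reached:

\begin{thm}\label{thm:inflation}
Let $s>0$ and $a\ge0$, and suppose that $s\le5/2$ or $a\le1/2$. For every $\e>0$ there is a Schwartz function $\omega_0$ with $u_0\in H^\infty$ such that
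\[
\|\omega_0\|_{H^{s,a}}\le\e,\qquad \sup_{t>0}\|\omega(t)\|_{H^s}\ge\e^{-1}.
\]
\end{thm}

Thus, for $a\ge1$, small $H^{s,a}$ data stay small in $H^s$ if and only if $s>5/2$. A weight of order $a$ suffices for some $s$ if and only if $a>1/2$. The two theorems leave open the region $\frac12<a<1$, $\frac52<s\le\frac32+\frac1{2a-1}$, and we do not know whether stability holds there.

The conditions for decay at the rate $|t|^{-1}$ are optimal up to their endpoints, see Remark \ref{rem:decay}. Theorem \ref{thm:intro} follows from the more flexible Theorem \ref{thm:main}. The latter also applies to the data considered in \cite{PW}, and removes the growth of their Sobolev norms (Remark \ref{rem:PW}).

\subsection{Background}
We describe the main points of the proof, and what they owe to earlier work.

\subsubsection*{Slow Curves}
A wave of frequency $N$ travels at speed $N^{-2}$. Seen from a lower frequency $\mu\ll N$ it is almost at rest. The growth of $H^s$ norms is therefore governed by integrals of $|\nabla u|$ along slow curves. These can be bounded even though $\int\|\nabla u\|_{L^\infty}dt$ diverges. To use this without losing derivatives, we show that a local average of the enstrophy at frequency $N$ is transported along such curves. The argument is related to Alinhac's ghost weight \cite{Al}, and to the use of density-flux identities by Ifrim and Tataru \cite{IT}.

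\subsubsection*{Bilinear Estimates and the Double Null Form}
If a free wave $v$ of unit frequency starts in a ball of radius $R$, then at time $T\gg R$ the function $|v|^2$ is essentially constant at scale $T/R$. Combined with a transversality estimate of the kind found in \cite{PV}, this improves bilinear $L^2$ bounds by a factor $(R/T)^{1/2}$. That is why a weight of order just above $1/2$ is enough, and why we need no $TT^*$ analysis of the resonant set as in \cite{PW}.

From \cite{PW} we take the double null form, which handles waves with nearly equal velocities, and an integration by parts in time near such interactions. The decomposition in space and frequency follows \cite{IP,PW}. We pass from free waves to solutions through the space $U^2$ of \cite{KT,HHK}, cutting time into short intervals in the spirit of \cite{KTz}.

\subsubsection*{Zonal Packets}
The obstruction in Theorem \ref{thm:inflation} is a long, thin and nearly zonal wave packet. It evolves almost linearly, but it shears the fluid for a long time. A large shear is turned into growth of norms by a high frequency perturbation, an idea due to Koch \cite{Ko} and Bourgain and Li \cite{BL}; see also \cite{AS}.

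\subsection{Plan of the Article}
Section \ref{sec:setup} contains the functional setting and the bootstrap argument. Section \ref{sec:curves} establishes the bounds along slow curves. The weighted estimate is proved in Section \ref{sec:HH} for comparable frequencies and in Section \ref{sec:LH} for separated ones. Theorem \ref{thm:inflation} is proved in Section \ref{sec:inflation}. The linear and bilinear tools are gathered in Section \ref{sec:aux}, which does not rely on Sections \ref{sec:curves}--\ref{sec:inflation}.

\section{Setup}\label{sec:setup}
We have $e^{tL}=e^{-it\Lambda(D)}$ with $\Lambda(\xi)=\xi_1|\xi|^{-2}$. In complex notation $\nabla\Lambda(\xi)=-\bar\xi^{-2}$, so that
\begin{equation}\label{eq:vel}
|\nabla\Lambda(\xi)|=|\xi|^{-2},\qquad |\nabla\Lambda(\xi)-\nabla\Lambda(\eta)|=\frac{|\xi+\eta|\,|\xi-\eta|}{|\xi|^2|\eta|^2}.
\end{equation}
The profile of a solution is $f(t):=e^{-tL}\omega(t)$. The equation is invariant under
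\begin{equation}\label{eq:scaling}
\omega(t,x)\mapsto\lambda^{-1}\omega(t/\lambda,\lambda x),\qquad\lambda\neq0.
\end{equation}
Taking $\lambda=-1$ shows that we need only consider $t\ge0$.

\subsubsection*{Notation}
The letters $N,M,\mu$ denote powers of two, and we set $N_+=\max(N,1)$ and $\ell_N=1+|\log N|$. Let $0\le\varphi\le1$ be smooth and radial, equal to $1$ for $|\xi|\le5/4$ and to $0$ for $|\xi|\ge8/5$. The projection $P_N$ has symbol $\varphi(\xi/N)-\varphi(2\xi/N)$. We write $\wt P_N=P_{N/2}+P_N+P_{2N}$, $\omega_N=P_N\omega$ and $\cK=\nabla^\perp(-\Delta)^{-1}$. Time is divided into $I_1=[0,1]$ and $I_T=[T/2,T]$, $T=2,4,\dots$

We say that $v$ \emph{has frequency $N$} if $\hat v$ is supported in $N/4\le|\xi|\le4N$. For such $v$ let
\[
v^*:=(\phi_N*|v|^2)^{1/2},\qquad \phi_N(x):=N^2\ip{Nx}^{-A},
\]
where $A$ is a large constant depending on $s$. Writing $v$ as its convolution with a Schwartz kernel gives
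\begin{equation}\label{eq:star}
|v|+N^{-1}|\nabla v|+N|\cK v|+|\nabla\cK v|\lesssim v^*,\qquad v^*(y)\lesssim\ip{N(x-y)}^{A/2}v^*(x).
\end{equation}

For an interval $I$, an \emph{atom} is a step function $\sum_j\mathbf 1_{I^j}(t)g_j$, where the $I^j$ are finitely many disjoint subintervals of $I$ and $\sum_j\|g_j\|_2^2\le1$. The norm $\|g\|_{U(I)}$ is the infimum of $\sum|\lambda_k|$ over all representations of $g$ as a series of atoms with coefficients $\lambda_k$. This is the space $U^2$, and its properties are recalled in Lemma \ref{lem:U}.

\subsubsection*{The Main Norm}
Fix parameters with
\begin{equation}\label{eq:param}
\tfrac12<a\le\tfrac{21}{20},\qquad p>2,\qquad p(a-\tfrac12)\ge1,\qquad s>\tfrac{3+p}2,\qquad s\ge pa.
\end{equation}
For each $N$ set
\[
\tau_N:=N_+^p,\qquad b_N:=\min(N^{1/4},N^{-s}),\qquad w_{N,S}:=b_N(\tau_N/S)^a\quad\text{for } S=\tau_N,2\tau_N,4\tau_N,\dots
\]
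Given $N$ and $S$ we write $R:=SN^{-2}$, which is the distance that a wave of frequency $N$ covers in time $S$. Let $\chi_{N,S}(x)=\varphi(x/R)$ if $S=\tau_N$, and $\chi_{N,S}(x)=\varphi(x/R)-\varphi(2x/R)$ otherwise. Define
\[
\|g\|_X:=\sup_{N,S}w_{N,S}^{-1}\|\chi_{N,S}P_Ng\|_2 .
\]
We decompose solutions as
\[
\omega_N=\sum_Sv_{N,S},\qquad v_{N,S}:=e^{tL}\wt P_Nh_{N,S},\qquad h_{N,S}:=\chi_{N,S}P_Nf.
\]
With $\delta:=s-\frac{3+p}2>0$, we shall often meet the summable sequences
\[
c_N:=N^{3/2}\tau_N^{1/2}b_N\ \le\ d_N:=N_+^{3/2}\tau_N^{1/2}b_N=\min(N^{1/4},N^{-\delta}).
\]
For $\mu\le N\le M$ one checks directly that
\begin{equation}\label{eq:mono}
\frac N\mu c_\mu\le d_\mu\Big(\frac{\tau_N}{\tau_\mu}\Big)^{1/p},\qquad \Big(\frac NM\Big)^{1/4}b_M\le b_N,\qquad \Big(\frac NM\Big)^{1/4}b_M\tau_M^a\le b_N\tau_N^a.
\end{equation}
If $S\gtrsim\tau_N$, then $N/S\lesssim\min(N,N^{-1},S^{-1/2})$. Hence an error $(N/S)^B$ with $B$ large absorbs any fixed power of $N$, $N^{-1}$ and $S$. We call such errors \emph{negligible}. They come from the kernel bounds of Lemma \ref{lem:kernel} and from the tails of $\phi_N$, and $B$ can be taken as large as needed by the choice of $A$.

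\subsubsection*{Main Theorem}
\begin{thm}\label{thm:main}
Assume \eqref{eq:param}. There is $\e_0>0$ such that, if $\|\omega_0\|_{H^s}+\|\omega_0\|_X\le\e\le\e_0$, then \eqref{eq:beta} has a unique solution in $L^\infty_{\rm loc}(\R;H^s\cap\dot H^{-1/8})$. It belongs to $C(\R;H^s)$ and satisfies
\[
\|\omega(t)\|_{H^s}+\|f(t)\|_X\lesssim\e,\qquad\|\omega(t)\|_\infty\lesssim_\gamma\e\ip t^{-\gamma},
\]
for every $\gamma\in[0,1]$ with $\gamma<a$ and $p\gamma<s-1$. The profile $f(t)$ converges in $H^s$ as $t\to\pm\infty$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:intro} from Theorem \ref{thm:main}]
For $N\ge1$ we have $\|\ip x^aP_Ng\|_2\lesssim N^{-s}\|g\|_{H^{s,a}}$ and $R\ge S/\tau_N$. For $N\le1$ we have $\|\ip{Nx}^aP_Ng\|_2\lesssim\|g\|_{H^{s,a}}$, and also $\|P_Ng\|_2\lesssim N^{1/2}\|g\|_{H^{s,a}}$ because $H^{s,a}\subset L^{4/3}$. So $H^{s,a}\subset X$.

Under \eqref{eq:range}, replace $a$ by $\min(a,1)$ and take $p$ slightly larger than $2/(2a-1)$. Then \eqref{eq:param} holds and $\gamma=1/2$ is allowed. If $s>3$ and $a>1$, take instead $a$ slightly above $1$ and $p$ slightly above $2$. Then $\gamma=1$ is allowed.
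\end{proof}

\begin{remark}\label{rem:PW}
The data in \cite{PW} are small in $H^r$ with $r\ge2.1/\sigma$, $0<\sigma\le 5\cdot10^{-5}$. Their pieces at frequency $N$ and distance $R$ have $L^2$ norm at most $\e N_+^{-4}(NR)^{-1-\sigma}$, and the proof there also uses that $\|u_0\|_2$ is small. Such data satisfy the hypotheses of Theorem \ref{thm:main} with $s=r$, $a=1+\sigma$, $p=r/a$ and $\gamma=1$. Their solutions are therefore bounded, and scatter, in $H^r$.
\end{remark}

\begin{remark}\label{rem:decay}
A bound $\|\omega(t)\|_\infty\lesssim|t|^{-1}\|\omega_0\|_{H^{s,a}}$ for small data implies the same bound for $e^{tL}$, by letting the amplitude tend to zero. Let $g=e^{-tL}k_N$, where $k_N$ is the kernel of $P_N$, so that $\|e^{tL}g\|_\infty\sim N^2$. We have $\|g\|_{H^{s,a}}\lesssim N^{s+1}$ if $t=N^2\ge1$, and $\|g\|_{H^{s,a}}\lesssim t^a$ if $N=1\le t$. Hence $s\ge3$ and $a\ge1$ are necessary.
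\end{remark}

\subsection{Proof of the Main Theorem}
We first consider data with $\hat\omega_0\in C_c^\infty(\R^2\setminus\{0\})$, so that the solution is smooth and global.

\subsubsection*{A Priori Assumptions}
Let $\e\le\e_1\ll1$ and $t_*>0$. From now on all time intervals are intersected with $[0,t_*]$. We assume that for all $N,S,T$
\begin{equation}\label{eq:BA}
\sup_{t\le t_*}\|h_{N,S}(t)\|_2\le\e_1w_{N,S},\qquad\|h_{N,S}\|_{U(I_T)}\le\e_1w_{N,S}\max(1,S/T)^{1/4}.
\end{equation}
Lemma \ref{lem:kernel} and the bound $\|h_{N,S}\|_1\lesssim R\|h_{N,S}\|_2$ give, for $\gamma\in[0,1]$ with $\gamma<a$,
\begin{equation}\label{eq:decay}
\|\omega_N(t)\|_\infty\lesssim\e_1N\sum_S\min(1,S/t)\,w_{N,S}\lesssim\e_1Nb_N\min(1,\tau_N/t)^\gamma.
\end{equation}
By \eqref{eq:param} we have $2/p<\min(1,a)$, and $s>p$ when $a>1$. Therefore
\begin{equation}\label{eq:u}
\sum_N\|u_N(t)\|_\infty\lesssim\e_1\ip t^{-2/p},\qquad\text{and}\qquad\sum_N\|u_N(t)\|_\infty\lesssim\e_1\ip t^{-1}\quad\text{if }a>1.
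\end{equation}

\subsubsection*{Weighted Estimate}
Sections \ref{sec:curves}--\ref{sec:LH} are devoted to the following statement.

\begin{prop}\label{prop:boot}
Assume \eqref{eq:BA} and let $\e_2:=\e+\e_1^{3/2}$. Then \eqref{eq:BA} holds with $C\e_2$ in place of $\e_1$, where $C$ is independent of $t_*$. Moreover
\begin{align}
&\sum_NN_+^{2s}\sup_{t\le t_*}\|\omega_N(t)\|_2^2\lesssim\e_2^2,\label{eq:Hs}\\
&\|h_{N,S}(t')-h_{N,S}(t)\|_2\lesssim\e_1^2w_{N,S}(N_+S/t)^{1/p}\qquad\text{for }S\le t\le t'\le t_*.\label{eq:Cauchy}
\end{align}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:local}, $\partial_tf$ is locally bounded in $X$. The best constant in \eqref{eq:BA} is thus finite and continuous in $t_*$, and it is at most $\e$ at $t_*=0$. Taking $\e_1=4C\e$, we conclude from Proposition \ref{prop:boot} that \eqref{eq:BA}--\eqref{eq:Cauchy} hold for all times.

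For general data, apply this to $\omega_0^n=\sum_{1/n\le N\le n}\sum_{S\le n}\wt P_N\chi_{N,S}P_N\omega_0$. These functions have norm $O(\e)$ in $H^s\cap X$ and converge to $\omega_0$. The solutions $\omega^n$ are bounded in $L^\infty(H^s\cap\dot H^{-1/8})$, and for each $N$ the functions $\partial_tP_N\omega^n$ are bounded in $L^\infty L^2$. A subsequence converges locally uniformly, together with its velocity, to a solution $\omega$. The first bound in \eqref{eq:BA}, and \eqref{eq:decay}, \eqref{eq:Hs}, \eqref{eq:Cauchy}, pass to the limit.

Summing \eqref{eq:decay} gives the decay. Each $P_Nf$ is continuous in $L^2$, and it converges as $t\to\infty$ by \eqref{eq:Cauchy}, since $\sum_Sw_{N,S}<\infty$. Then \eqref{eq:Hs} gives continuity and convergence in $H^s$.

Finally, any solution in the stated class has $u,\nabla u\in L^\infty$ and $u\omega\in L^2$. By Duhamel's formula, the velocities of two solutions with the same data differ by a function in $L^2$. The usual energy estimate shows that this difference vanishes.
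\end{proof}

\subsection{Splitting of the Nonlinearity}
Let $\Pi_m$ be the bilinear operator with symbol $m(\xi,\eta)$, where $\xi,\eta$ are the input frequencies. Then $-u\cdot\nabla\omega=\cB(\omega,\omega)$, where
\begin{equation}\label{eq:symbol}
\cB(v_1,v_2):=-\tfrac12(\cK v_1\cdot\nabla v_2+\cK v_2\cdot\nabla v_1)=\Pi_{\mathfrak m}(v_1,v_2),\qquad\mathfrak m=-\frac{(\xi^\perp\cdot\eta)\,(\xi+\eta)\cdot(\xi-\eta)}{2|\xi|^2|\eta|^2}.
\end{equation}
The symbol vanishes to second order at $\xi=\pm\eta$. This is the double null form of \cite{PW}.

Let $K$ be a large power of two. Throughout, $N'$ ranges over $\{N/2,N,2N\}$. We have
\begin{equation}\label{eq:split}
\begin{gathered}
\partial_t\omega_N-L\omega_N=\cL_N+\cH_N,\\
\cL_N:=2\sum_{\mu\le N/K}\sum_{N'}P_N\cB(\omega_\mu,\omega_{N'}),\qquad\cH_N:=P_N\cB(\omega_{>N/K},\omega_{>N/K}).
\end{gathered}
\end{equation}
The constants are chosen in the order $A$, $C_1$ (Lemma \ref{lem:transport}), $K$, $C_0$, each large in terms of the previous ones, and $\e_1$ is chosen last. We set $J_S:=[0,S/C_0]$.

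\section{Preliminary Bounds along Slow Curves}\label{sec:curves}
Let $\cC_N$ be the set of Lipschitz curves $Y:[0,t_*]\to\R^2$ with
\[
|\dot Y(t)|\le C_1N^{-2}+\e_1^{1/2}\ip t^{-2/p}.
\]
Note that $\cC_{N'}\subset\cC_{N/2}$. For $S\ge\tau_N$ we have $S^{1-2/p}\le SN_+^{-2}\le R$. Hence
\begin{equation}\label{eq:move}
\text{a curve in $\cC_{N/2}$ moves by at most $R/8$ during $J_S$.}
\end{equation}
For $v$ of frequency $N$ define
\[
\|v\|_{E_N(J\times\Omega)}^2:=\sup_\Gamma\int_J\int_\Omega\Gamma\,(v^*)^2\,dx\,dt.
\]
The supremum is over all Borel functions $\Gamma\ge0$ with $\int\Gamma(t,Y(t))\,dt\le1$ for every $Y\in\cC_N$. We may take $\Gamma$ to depend only on $t$, and constant curves belong to $\cC_N$. So for continuous $v$
\begin{equation}\label{eq:Ebounds}
\sup_{t\in J}\|v^*(t)\|_{L^2(\Omega)}\le\|v\|_{E_N(J\times\Omega)}\le\big\|\sup_{t\in J}v^*(t)\big\|_{L^2(\Omega)}.
\end{equation}

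\subsection{Transport of the Enstrophy}
\begin{lemma}\label{lem:transport}
Let $v$ be real, of frequency $N$, and solve $\partial_tv+\bar u\cdot\nabla v=Lv+F$ on $J=[t_0,t_1]$, where $\bar u=0$ or $\bar u=u_{\le N/K}$. Suppose that every curve in $\cC_N$ which meets $\Omega$ during $J$ stays in $\Omega'$ during $J$. Then
\[
\|v\|_{E_N(J\times\Omega)}^2\lesssim\int_{\Omega'}v^*(t_0)^2\,dx+\int_J\int_{\Omega'}\phi_N*|vF|\,dx\,dt.
\]
In particular, by Lemma \ref{lem:U},
\begin{equation}\label{eq:EU}
\|v_{N,S}\|_{E_N(I_T\times\R^2)}\lesssim\|h_{N,S}\|_{U(I_T)}.
\end{equation}
\end{lemma}

\begin{proof}
Write $v=\Delta\psi$. Then $vLv=\nabla\cdot\mathbf F$ with $\mathbf F=\partial_1\psi\nabla\psi-\frac12|\nabla\psi|^2(1,0)$. By \eqref{eq:star} and $\phi_N*\phi_N\lesssim\phi_N$ we have $2|\phi_N*\mathbf F|\le C_1N^{-2}(v^*)^2$, which defines $C_1$. For $\sigma>0$ let $e=(v^*)^2+\sigma\phi_N$. Then
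\[
\partial_te+\nabla\cdot(Ve)=2\phi_N*(vF),\qquad V:=e^{-1}\phi_N*(\bar uv^2-2\mathbf F).
\]
The field $V$ is Lipschitz in $x$, and $|V|\le C_1N^{-2}+\|\bar u\|_\infty$. By \eqref{eq:u} its integral curves belong to $\cC_N$. The measure $e(t)\,dx$ is the push-forward of $e(t_0)\,dx$ by the flow of $V$, plus the time integral of the push-forwards of the source. Integrate $\Gamma\mathbf 1_\Omega$ against this representation. Each trajectory contributes at most $1$, and only those that stay in $\Omega'$ contribute. Now let $\sigma\to0$.
\end{proof}

\subsection{Low Frequencies along Slow Curves}
For a curve $Y$ let
\[
\cI_{\mu,T}(Y):=T^{1/2}\|\omega_\mu^*(t,Y(t))\|_{L^2(I_T)}.
\]

\begin{lemma}\label{lem:slow}
Let $Y\in\cC_{N/2}$ and $\Gamma_N:=\sum_{\mu\le N/K}\omega_\mu^*$. Then
\begin{equation}\label{eq:Gamma}
\int_0^{t_*}\Gamma_N(t,Y(t))\,dt\lesssim\e_1.
\end{equation}
If $S\ge\tau_N$, $T\le S/C_0$ and $|Y(t)|\le R$ for some $t\in I_T$, then
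\begin{equation}\label{eq:cuts}
\frac N\mu\,\cI_{\mu,T}(Y)\lesssim\e_1d_\mu\ell_\mu(S/T)^{1/2}\qquad\text{for all }\mu\le N/K.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\mu\le N/K$. If $T\le\tau_\mu$, the Strichartz estimate \eqref{eq:Strichartz}, Lemma \ref{lem:U} and \eqref{eq:BA} give
\begin{equation}\label{eq:early}
\cI_{\mu,T}\lesssim T^{1/2}\mu^{3/2}\ell_\mu\sum_{S_1}\|h_{\mu,S_1}\|_{U(I_T)}\lesssim\e_1c_\mu\ell_\mu(T/\tau_\mu)^{1/4}.
\end{equation}

Let $T>\tau_\mu$. For $t\ge\tau_\mu/2$ we have $\ip t^{-2/p}\lesssim\mu^{-2}$, and hence $|\dot Y|\le c_*\mu^{-2}$, with $c_*$ as in Section \ref{sec:aux}. By Lemmas \ref{lem:curve} and \ref{lem:U}, the piece $v_{\mu,S_1}$ contributes to $\cI_{\mu,T}$ at most a multiple of
\[
\e_1\mu^{3/2}\min(S_1,T)^{1/2}\max(1,S_1/T)^{1/4}w_{\mu,S_1}.
\]
The sum over all $S_1$ is $O(\e_1c_\mu)$. The sum over $S_1\gtrsim T$ is $O(\e_1c_\mu(\tau_\mu/T)^{a-1/2})$.

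Call $T$ \emph{exceptional} if $(8C_*)^{-1}T\mu^{-2}\le|Y(t)|\le4C_*T\mu^{-2}$ for some $t\in I_T$. If $T_0>\tau_\mu$ is exceptional, then $|Y(t)|\le(4C_*T_0+c_*t)\mu^{-2}$ at all later times. Since $c_*=(16C_*)^{-1}$, there are only $O(1)$ exceptional values of $T$. For the other values, \eqref{eq:annulus} shows that the pieces with $S_1\le T/(8C_*)$ contribute $O(\e_1T\mu b_\mu(\mu/T)^2)$, which is $O(\e_1c_\mu\tau_\mu/T)$. Since $a-\frac12\ge\frac1p$, we obtain
\begin{equation}\label{eq:late}
\cI_{\mu,T}\lesssim\e_1c_\mu\quad\text{if $T$ is exceptional},\qquad\cI_{\mu,T}\lesssim\e_1c_\mu(\tau_\mu/T)^{1/p}\quad\text{otherwise.}
\end{equation}
Summing \eqref{eq:early} and \eqref{eq:late} over $T$ and $\mu$ proves \eqref{eq:Gamma}.

We turn to \eqref{eq:cuts}. If $T\le\tau_\mu$, or if $T$ is not exceptional, then \eqref{eq:mono} bounds the left side by $C\e_1d_\mu\ell_\mu(\tau_N/T)^{1/p}$, which suffices. If $T$ is exceptional, then \eqref{eq:move} gives $T\mu^{-2}\lesssim R$, that is $N/\mu\lesssim(S/T)^{1/2}$.
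\end{proof}

\section{The Weighted Estimate: Comparable Frequencies}\label{sec:HH}
\begin{prop}\label{prop:HH}
For every fixed $K$, with constants depending on $K$,
\begin{align}
\|\cH_N\|_{L^1([0,t_*];L^2)}&\lesssim\e_1^2b_NN_+^{-\delta/2},\label{eq:H1}\\
\Big\|\int_{I_T\cap[0,t]}e^{-t'L}\cH_N(t')\,dt'\Big\|_{U(I_T)}&\lesssim\e_1^2b_N(\tau_N/T)^a.\label{eq:H2}
\end{align}
If $C_0$ is large in terms of $K$, then also
\begin{equation}\label{eq:H3}
\|\cH_N\|_{L^1(J_S;L^2(|x|\ge R/16))}\lesssim\e_1^2w_{N,S}.
\end{equation}
\end{prop}

The function $\cH_N$ is a sum of terms $P_N\cB(\omega_{N_1},\omega_{N_2})$ with $N_1\sim N_2\sim M\gtrsim N$. We fix one of them. After rescaling by $M$, the double null form \eqref{eq:symbol} lets us write the symbol as $\sum_{\pm}\sum_{\theta\lesssim1}\theta^2m_\theta^\pm$. Here $\theta$ is dyadic, and $m_\theta^\pm$ belongs to the class $\cS_\theta^\pm$ of Section \ref{sec:aux}, so it is supported where $|\xi\pm\eta|\sim\theta$. If $N\ll M$, only the sign $+$ and $\theta\sim N/M$ occur.

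Let $\cB_\theta^\pm$ be the corresponding operators in the original variables. Let $v_i=v_{N_i,S_i}$ and $h_i=h_{N_i,S_i}$, and by symmetry assume $S_1\le S_2$. Put $\mathsf h=\|h_1\|_{U(I_T)}\|h_2\|_{U(I_T)}$. Lemmas \ref{lem:null} and \ref{lem:U} give
\begin{equation}\label{eq:gen}
\|\cB_\theta^\pm(v_1,v_2)\|_{L^1(I_T;L^2)}\lesssim(\theta M)^{3/2}\min(S_1,T)^{1/2}\min\Big(1,\frac{S_2}{\theta T}\Big)^2\mathsf h,
\end{equation}
except in the \emph{coherent case}, in which the sign is $-$ and $S_2\ll\min(M/\theta,\theta T)$. In that case
\begin{equation}\label{eq:coh}
\|\cB_\theta^-(v_1,v_2)\|_{L^1(I_T;L^2)}\lesssim\theta^2MS_1\min\Big(1,\frac M{\theta^2T}\Big)^4\mathsf h.
\end{equation}

\subsection{Proof of \eqref{eq:H1}, and of \eqref{eq:H2} for $a\le1$}
Since $a>1/2$,
\[
\sum_{S_1}\min(S_1,T)^{1/2}\max(1,S_1/T)^{1/4}w_{M,S_1}\lesssim\tau_M^{1/2}b_M,
\]
\[
\sum_{S_2}\min\Big(1,\frac{S_2}{\theta T}\Big)^2\max(1,S_2/T)^{1/4}w_{M,S_2}\lesssim b_M\Big(\frac{\tau_M}{\theta T}\Big)^a.
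\]
So for $T>\tau_M$ the terms \eqref{eq:gen} add up to $O(\e_1^2\theta^{3/2-a}c_Mb_M(\tau_M/T)^a)$. For $T\le\tau_M$ the coherent case does not occur, and \eqref{eq:gen} gives the total
\[
\e_1^2(\theta M)^{3/2}T^{1/2}(\tau_M/T)^{1/2}b_M^2=\e_1^2\theta^{3/2}c_Mb_M.
\]
As $3/2-a>1/4$, the sum of all non-coherent terms over $\theta$ is bounded by
\begin{equation}\label{eq:noncoh}
C\e_1^2(N/M)^{1/4}c_Mb_M\min(1,\tau_M/T)^a.
\end{equation}
In the coherent case $N\sim M$ and $T>\tau_M$. Since $\sum_{S_1\le S_2}S_1w_{M,S_1}w_{M,S_2}\lesssim\tau_Mb_M^2$, the terms \eqref{eq:coh} add up to at most
\begin{equation}\label{eq:cohsum}
C\e_1^2c_Mb_M(\tau_M/M)^{1/2}\,\theta^2\min\Big(1,\frac M{\theta^2T}\Big)^4.
\end{equation}
Because $M\le\tau_M$, the sum of \eqref{eq:cohsum} over $\theta$ is $O(\e_1^2c_Mb_M\tau_M/T)$.

Summing over $T$ costs a factor $\ell_M$, and $\sum_{M\gtrsim N}c_M\ell_M\lesssim N_+^{-\delta/2}$. With \eqref{eq:mono} this proves \eqref{eq:H1}. If $a\le1$, summing over $M$ alone gives $\|\cH_N\|_{L^1(I_T;L^2)}\lesssim\e_1^2b_N(\tau_N/T)^a$, which implies \eqref{eq:H2}.

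\subsection{Proof of \eqref{eq:H2} for $a>1$}
The bound \eqref{eq:noncoh} is still sufficient. Let $N\sim M$, $T>\tau_M$, and set
\[
T_0=T/M,\qquad R_0=\tau_M/M\ge M_+,\qquad\theta_0=T_0^{-0.49}.
\]
The sum of \eqref{eq:cohsum} over $\theta>\theta_0$ is $O(\e_1^2c_Mb_MR_0^{1/2}T_0^{-1.06})$. This is acceptable, because $R_0/T_0=\tau_M/T$ and $a\le1.05$. It remains to estimate
\[
G(t):=\int_{T/2}^te^{-t'L}\sum_{\theta\le\theta_0}\cB_\theta^-(\omega_{N_1},\omega_{N_2})\,dt'.
\]
Since $u\cdot\nabla\omega$ is a linear combination of second derivatives of $u\otimes u$, \eqref{eq:u} gives
\[
\|\partial_tP_Mf\|_2\lesssim M^2\sum_\mu\|u_\mu\|_\infty\sum_{M'\gtrsim M}\|u_{M'}\|_2\lesssim\e_1^2\ip t^{-1}Mb_M.
\]
Now pass to the variables $(t/M,Mx)$, and let $f_i(t,x)=P_{N_i}f(Mt,x/M)$. The $L^2$ norm of $G$ in the old variables equals that of the Duhamel integral formed from $f_1,f_2$ in the new ones. With $\beta=\e_1Mb_M$, we have on $[T_0/2,T_0]$
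\[
\|f_i\|_2\lesssim\beta,\qquad\|f_i\|_1\lesssim R_0\beta,\qquad\|\partial_tf_i\|_{L^1L^2}\lesssim R_0\beta.
\]
The dispersive estimate and Lemma \ref{lem:symbols}(i) give
\begin{equation}\label{eq:GBV}
\|\partial_tG\|_{L^1L^2}\lesssim\theta_0^2R_0\beta^2.
\end{equation}

Next, $\hat G(t,\zeta)$ is a constant multiple of
\[
\int_{T_0/2}^t\int e^{it'\Phi}m(\zeta-\eta,\eta)\hat f_1(\zeta-\eta)\hat f_2(\eta)\,d\eta\,dt',\qquad\Phi=\Lambda(\zeta)-\Lambda(\zeta-\eta)-\Lambda(\eta).
\]
Here $|m|\lesssim\theta_0^2$, and on the support of $m$ we have $|\zeta|\sim1$ and $|\eta-\zeta/2|\lesssim\theta_0$. In particular $\Phi=-3\Lambda(\zeta)+O(\theta_0)$.

On the strip $|\zeta_1|\le CT_0^{-1/3}$ we use $|\hat G|\lesssim T_0\theta_0^4R_0^2\beta^2$. Outside the strip $|\Phi|\gtrsim T_0^{-1/3}$, and we integrate by parts in $t'$. We then estimate $\partial_t\hat f_i$ in $L^1_tL^2$ and the undifferentiated factors in $L^\infty$, which gives $O(T_0^{1/3}\theta_0^4R_0^2\beta^2)$ in $L^2$. Altogether
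\[
\sup_t\|G(t)\|_2\lesssim T_0^{5/6}\theta_0^4R_0^2\beta^2.
\]
This supremum is also bounded by \eqref{eq:GBV}. Lemma \ref{lem:U} therefore yields
\[
\|G\|_U\lesssim T_0^{5/12}\theta_0^3R_0^{3/2}\beta^2\le R_0^{1/2}\beta^2\cdot R_0T_0^{-1.05}\le\e_1^2c_Mb_M(\tau_M/T)^a.
\]
This proves \eqref{eq:H2}.

\subsection{Proof of \eqref{eq:H3}}
During $J_S$, a wave of frequency $N_i>N/K$ travels at most $C_*K^2R/C_0\le2^{-10}R$. Suppose that $S_iN_i^{-2}\le2^{-10}R$ for $i=1$ or $i=2$. By Lemma \ref{lem:kernel}, the $L^1$ norm of $\cB(v_1,v_2)$ on $|x|\ge R/32$ is then $O((N/S)^B\|h_1\|_2\|h_2\|_2)$. Bernstein's inequality and the decay of the kernel of $P_N$ show that such terms make a negligible contribution to \eqref{eq:H3}, also after summation.

In the remaining terms $S_1,S_2\gtrsim\bar S:=\max(S,\tau_M)\gtrsim T$. By \eqref{eq:gen} and \eqref{eq:mono}, their sum on one interval $I_T$ is at most a multiple of
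\[
\e_1^2N^{3/2}\bar S^{1/2}\big(b_M(\tau_M/\bar S)^a\big)^2\lesssim\e_1^2c_M(\tau_M/\bar S)^{a-1/2}w_{N,S}.
\]
There are $O(\log2\bar S)$ intervals, and $(\tau_M/\bar S)^{a-1/2}\log2\bar S\lesssim\ell_M$. Summing over $M$ completes the proof of Proposition \ref{prop:HH}. \qed

\section{The Weighted Estimate: Separated Frequencies}\label{sec:LH}
We now prove Proposition \ref{prop:boot}. For times $t\le S/C_0$ we estimate $h_{N,S}$ by the energy method. For later times Duhamel's formula is enough.

Write \eqref{eq:split} in the form
\[
\partial_t\omega_N+u_{\le N/K}\cdot\nabla\omega_N=L\omega_N+F_N.
\]
Then $F_N-\cH_N$ is the sum of the terms $-[P_N,u_\mu\cdot\nabla]\omega_{N'}$ and $-P_N(u_{N'}\cdot\nabla\omega_\mu)$. By \eqref{eq:star} and the mean value theorem,
\begin{equation}\label{eq:pointwise}
|F_N|\lesssim\Gamma_N\sum_{N'}\omega_{N'}^*+|\cH_N|,\qquad|\cL_N|\lesssim\sum_{\mu\le N/K}\frac N\mu\,\omega_\mu^*\sum_{N'}\omega_{N'}^*.
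\end{equation}
By \eqref{eq:Gamma}, $\Gamma_N/(C\e_1)$ is an admissible weight in the definition of each $E_{N'}$.

\subsection{Unweighted Bounds}
Let $\alpha_N=\|\omega_N\|_{E_N([0,t_*]\times\R^2)}$. Since $t_*<\infty$ and $\Gamma_N$ is bounded uniformly in $N$, Lemma \ref{lem:transport}, \eqref{eq:BA} and \eqref{eq:H1} show that $\sup_N\alpha_N/b_N$ is finite. Using \eqref{eq:pointwise}, the Cauchy--Schwarz inequality and \eqref{eq:H1}, we find
\begin{equation}\label{eq:source}
\iint|\omega_NF_N|\,dx\,dt\lesssim\alpha_N\Big(\e_1\sum_{N'}\alpha_{N'}+\e_1^2b_NN_+^{-\delta/2}\Big).
\end{equation}
Lemma \ref{lem:transport} then gives
\[
\alpha_N\lesssim\|\omega_N(0)\|_2+\e_1\sum_{N'}\alpha_{N'}+\e_1^2b_NN_+^{-\delta/2}.
\]
Divide by $b_N$ and take the supremum to get
\begin{equation}\label{eq:alpha}
\alpha_N\lesssim\e_2b_N.
\end{equation}
Taking instead the $\ell^2$ norm over $1\le N\le N_0$, and letting $N_0\to\infty$, we obtain \eqref{eq:Hs}.

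\subsection{The Exterior Region}
Let
\[
\kappa:=\sup_N\sup_{S>\tau_N}w_{N,S}^{-1}\|\omega_N\|_{E_N(J_S\times\{|x|\ge R/4\})}.
\]

\medskip\noindent\emph{Step 1: Enlarging the region.} We claim that
\begin{equation}\label{eq:enlarge}
\|\omega_{N'}\|_{E_{N'}(J_S\times\{|x|\ge R/32\})}\lesssim(\kappa+\e_1)w_{N,S}.
\end{equation}
If $S\lesssim\tau_N$, this follows from \eqref{eq:alpha}. Otherwise choose $S'\in\tau_{N'}2^{\mathbb N}$ with $S/128<S'\le S/64$. On $J_{S'}$ the claim follows from the definition of $\kappa$. The rest of $J_S$ is covered by $O(1)$ intervals $I_T$ with $T\sim S/C_0$, and there we decompose $\omega_{N'}=\sum v_{N',S_2}$. The pieces with $S_2\le S/C_0$ are negligible on $|x|\ge R/32$, by Lemma \ref{lem:kernel} and \eqref{eq:Ebounds}. The others contribute $O(\e_1w_{N,S})$, by \eqref{eq:EU} and \eqref{eq:BA}.

The same splitting shows that $\|\omega_{N'}^*(t)\|_{L^2(|x|\ge R/32)}\lesssim\e_1w_{N,S}$ for all $t\in J_S$.

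\medskip\noindent\emph{Step 2: The energy estimate.} By \eqref{eq:move} we may apply Lemma \ref{lem:transport} with $\Omega=\{|x|\ge R/4\}$ and $\Omega'=\{|x|\ge R/8\}$. The initial term is $O(\e^2w_{N,S}^2)$. By \eqref{eq:source} and \eqref{eq:alpha}, the part of $|\omega_NF_N|$ located in $|x|\le R/16$ contributes $O((N/S)^{A-2}\e_2^2b_N^2)$.

On $|x|\ge R/16$ we use \eqref{eq:pointwise} and \eqref{eq:H3}. The last remark of Step 1 and the boundedness of $\Gamma_N$ first show that $\kappa<\infty$. Using \eqref{eq:enlarge} instead, we get
\[
\kappa^2\lesssim\e_2^2+\e_1(\kappa+\e_1)^2+\e_1^2(\kappa+\e_1).
\]
Hence $\kappa\lesssim\e_2$.

Let $\Omega_S=\{|x|\ge R/4\}$ if $S>\tau_N$, and $\Omega_S=\R^2$ if $S=\tau_N$. For $t\in J_S$, Lemma \ref{lem:kernel} gives
\begin{equation}\label{eq:chi}
\|\chi_{N,S}e^{-tL}\wt P_Ng\|_2\lesssim\|g\|_{L^2(\Omega_S)}+(N/S)^B\|g\|_2.
\end{equation}
With $g=\omega_N(t)$ we conclude that
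\begin{equation}\label{eq:extsup}
\sup_{t\in J_S}\|h_{N,S}(t)\|_2\lesssim\e_2w_{N,S}.
\end{equation}

\medskip\noindent\emph{Step 3: The variation in time.} Let $T\le S/C_0$. Cover $\Omega_S$ by the sets $D_{S'}=\Omega_{S'}\cap\{|x|\le S'N^{-2}\}$ with $S'\ge S$. We use the weight $\mathbf 1_{I_T\times D_{S'}}(\omega_\mu^*)^2$ in the definition of $E_{N'}$. Its integrals along curves are bounded by \eqref{eq:cuts}. Together with \eqref{eq:enlarge} and \eqref{eq:alpha}, this gives
\[
\frac N\mu\,T^{1/2}\|\omega_\mu^*\omega_{N'}^*\|_{L^2(I_T\times D_{S'})}\lesssim\e_1^2d_\mu\ell_\mu(S'/T)^{1/2}w_{N,S'}.
\]
We can sum over $\mu$, and over $S'$ because $a>1/2$. By \eqref{eq:pointwise},
\[
\|\cL_N\|_{L^1(I_T;L^2(\Omega_S))}\lesssim\e_1^2(S/T)^{1/2}w_{N,S}.
\]
The same bound holds for $\cH_N$, by \eqref{eq:H3} or \eqref{eq:H1}. Apply \eqref{eq:chi} to $g=\cL_N+\cH_N$, noting that $\|g\|_2\lesssim N\|u\|_\infty\|\omega\|_2\lesssim N\e_1^2$. We obtain
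\[
\|\partial_th_{N,S}\|_{L^1(I_T;L^2)}\lesssim\e_1^2(S/T)^{1/2}w_{N,S}.
\]
Lemma \ref{lem:U} and \eqref{eq:extsup} now give
\begin{equation}\label{eq:extU}
\|h_{N,S}\|_{U(I_T)}\lesssim\e_2(S/T)^{1/4}w_{N,S},\qquad T\le S/C_0.
\end{equation}

\subsection{The Interior Region}
Let $T>S/C_0$, so that $T\gtrsim\tau_N$. Choose $C_2$ large in terms of $C_0$. In this subsection we use the splitting \eqref{eq:split} with $K$ replaced by a constant $K'$ which is large in terms of $C_2$. By \eqref{eq:H2}, the term $\cH_N$ changes $h_{N,S}$ by $O(\e_1^2w_{N,S}(S/T)^a)$ in $U(I_T)$. The term $\cL_N$ contributes a sum of expressions
\[
F:=\chi_{N,S}e^{-tL}P_N\cB(v_1,v_2),\qquad v_1=v_{\mu,S_1},\quad v_2=v_{N',S_2},\quad\mu\le N/K'.
\]
We write $h_1,h_2$ for the corresponding pieces of the profile, and set $\nu=\mu_+/N_+\ge\mu/N$.

\medskip\noindent\emph{Negligible cases.} In each of the following cases $\|F(t)\|_2\lesssim(N/T)^B\|h_1(t)\|_2\|h_2(t)\|_2$ on $I_T$. In (a) and (b) we use Lemma \ref{lem:kernel} and the bound $\|\cK v_1\|_\infty\lesssim\|h_1\|_2$.

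(a) $S_2\ge C_2T$. Then $v_2$ is concentrated in $|x|\gtrsim S_2N^{-2}$, and hence so is $e^{-tL}P_N\cB(v_1,v_2)$. But $\chi_{N,S}$ is supported in $|x|\le2C_0TN^{-2}$.

(b) $S_2<C_2T$ and $S_1\le T/C_2$. Then $v_2$ is concentrated in $|x|\lesssim C_2TN^{-2}$. By \eqref{eq:annulus}, $v_1$ is concentrated in $|x|\gtrsim T\mu^{-2}$. These regions are far apart by the choice of $K'$.

(c) $S_2\le S/C_2$ and $\nu T\le S/C_2$. Fix the frequency $\eta$ of $v_1$. Up to a modulation, $h_2$ is then acted on by a multiplier
\[
e^{it(\Lambda(\xi+\eta)-\Lambda(\xi))}n_\eta(\xi),\qquad |\partial_\xi^\alpha n_\eta|\lesssim(N/\mu)N^{-|\alpha|},
\]
supported in $|\xi|\sim N$. The derivatives of order $j\geq1$ of the phase are $O(\nu TN^{-1-j})$, and $\nu TN^{-2}\le R/C_2$. So the kernel of the multiplier is $O((N/\mu)N^2(N|x|)^{-B})$ for $|x|\ge R/4$. The supports of $h_2$ and $\chi_{N,S}$ are at least this far apart. Integrate in $\eta$, using $\|\hat v_1\|_1\lesssim\mu\|h_1\|_2$. The claim follows, since $T\le SN_+$ implies $(N/S)^2\le N/T$.

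\smallskip
The sum of all these terms is $O(\e_1^2w_{N,S}S/T)$ in $L^1(I_T;L^2)$.

\medskip\noindent\emph{The remaining terms.} Now $S_1\gtrsim T\gtrsim S_2$, and either $S_2\gtrsim S$ or $\nu T\gtrsim S$. Lemmas \ref{lem:product}(ii) and \ref{lem:U} and the bound \eqref{eq:BA} give
\[
\sum_{S_1\gtrsim T}\|F\|_{L^1(I_T;L^2)}\lesssim\e_1^2N\min(\mu T,NS_2)^{1/2}\,b_\mu(\tau_\mu/T)^a\,w_{N',S_2}.
\]
For $S_2\gtrsim S$ we use the first entry of the minimum. By \eqref{eq:mono} and $a-\frac12\ge\frac1p$, the sum over these $S_2$ is at most a multiple of
\[
\e_1^2\frac N\mu c_\mu(\tau_\mu/T)^{a-1/2}w_{N,S}\lesssim\e_1^2d_\mu(S/T)^{1/p}w_{N,S}.
\]
If $\nu T\gtrsim S$ we use the second entry, and sum over all $S_2$. The result is at most a multiple of
\[
\e_1^2N^{3/2}\tau_N^{1/2}b_Nb_\mu(\tau_\mu/T)^a\le\e_1^2w_{N,S}\Big(\frac S{\nu T}\Big)^a\big[N_+^{3/2-a}\tau_N^{1/2-a}\big]\mu_+^ab_\mu\tau_\mu^a.
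\]
The bracket is nonincreasing in $N$, because $p(a-\frac12)\ge1>\frac32-a$. Replacing $N$ by $\mu$ in it, we get the bound $\e_1^2w_{N,S}d_\mu(S/\nu T)^a$.

\medskip\noindent\emph{Conclusion.} We have shown that
\[
\|h_{N,S}-h_{N,S}(\min I_T)\|_{U(I_T)}\lesssim\e_1^2w_{N,S}\Big[(S/T)^{1/p}+\sum_{\mu:\,\nu T\gtrsim S}d_\mu(S/\nu T)^a\Big].
\]
The sum of the brackets over $T>S/C_0$ is $O(1)$. Together with \eqref{eq:extsup} and \eqref{eq:extU}, this improves \eqref{eq:BA} as claimed. Since $\nu\ge1/N_+$, each bracket is also $O((N_+S/T)^{1/p})$, which gives \eqref{eq:Cauchy}. Proposition \ref{prop:boot} is proved. \qed

\section{Norm Inflation}\label{sec:inflation}
This section proves Theorem \ref{thm:inflation}. We denote the flow map of $u$ by $\Xi_t$.

\subsection{Large Deformation}
\begin{lemma}\label{lem:deform}
Let $s\le5/2$ or $a\le1/2$. For all $\e,\kappa>0$ there are a Schwartz function $\psi_0$ and a time $t_1>0$ such that $\omega_0=-\Delta\psi_0$ satisfies $\|\omega_0\|_{H^{s,a}}\le\e$ and $|D\Xi_{t_1}(0)|\ge\kappa$.
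\end{lemma}

\begin{proof}
Fix real functions $\alpha,\beta$ with $\alpha\in C_c^\infty((-\infty,0))$ and $\hat\beta\in C_c^\infty(\R\setminus\{0\})$. For $\lambda\gg1$ let $\psi_0=\lambda^{-1}\alpha(x_1/\lambda)\beta(x_2)$. Then
\[
e^{tL}\psi_0=\lambda^{-1}\Psi_\lambda(t/\lambda,x_1/\lambda,x_2),\qquad\hat\Psi_\lambda(t,\xi)=e^{-it\xi_1/(\xi_2^2+\lambda^{-2}\xi_1^2)}\widehat{\alpha\otimes\beta}(\xi).
\]
As $\lambda\to\infty$, $\Psi_\lambda$ converges in every $H^k$, locally uniformly in time, to the function $\Psi$ with symbol $e^{-it\xi_1/\xi_2^2}$. For fixed $\xi_2$ this limit is a translation in $x_1$ at speed $\xi_2^{-2}$. Hence $\partial_2^2\Psi(t,0)$ vanishes for $t$ larger than some $t_0$, and
\[
\sigma:=\int_0^{t_0}\partial_2^2\Psi(t,0)\,dt=-\beta^{(4)}(0)\int\alpha.
\]

The linear velocity $\bar u=\nabla^\perp e^{tL}\psi_0$ has $\bar u_1=O(\lambda^{-1})$ and $\bar u_2=O(\lambda^{-2})$, and each $x_1$ derivative gains a factor $\lambda^{-1}$. On $[0,\lambda t_0]$ we therefore have $\|\bar u\|_{W^{4,\infty}}\lesssim\lambda^{-1}$ and $\|\bar u\cdot\nabla\bar u\|_{H^3}\lesssim\lambda^{-5/2}$. The velocity solves $\partial_tu+\mathbb P(u\cdot\nabla u)=Lu$, where $\mathbb P$ is the Leray projection. The energy estimate for $z=u-\bar u$ reads
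\[
\frac d{dt}\|z\|_{H^3}\lesssim\lambda^{-1}\|z\|_{H^3}+\|z\|_{H^3}^2+\lambda^{-5/2},
\]
so $\|z\|_{H^3}\lesssim\lambda^{-3/2}$ on $[0,\lambda t_0]$. It follows that the two components of $\Xi_t(0)$ are $O(1)$ and $O(\lambda^{-1/2})$ respectively. Consequently, uniformly for $t\le t_0$,
\[
\lambda\,Du(\lambda t,\Xi_{\lambda t}(0))\to\begin{pmatrix}0&\partial_2^2\Psi(t,0)\\0&0\end{pmatrix},\qquad\text{and so}\qquad D\Xi_{\lambda t_0}(0)\to\begin{pmatrix}1&\sigma\\0&1\end{pmatrix}.
\]
It remains to make $|\sigma|$ large with small data.

Suppose that $a\le1/2$, and let $2k\ge s$ be an even integer. Then
\[
\limsup_{\lambda\to\infty}\|\omega_0\|_{H^{2k,1/2}}\lesssim\||x_1|^{1/2}\alpha\|_2\|\beta\|_{H^{2k+2}}.
\]
Fix $\beta$ with $\beta^{(4)}(0)\ne0$. Since $|x_1|^{-1/2}\notin L^2$, we can choose $\alpha$ with $\||x_1|^{1/2}\alpha\|_2$ as small, and $\int\alpha$ as large, as we wish.

Suppose that $s\le5/2$; we may assume that $a$ is an integer. Apply the scaling \eqref{eq:scaling} with the same $\lambda$. This does not change the values taken by $D\Xi_t(0)$, and the new stream function is $\lambda^{-4}\alpha(x_1)\beta(\lambda x_2)$. By Plancherel's theorem the new vorticity satisfies
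\[
\limsup_{\lambda\to\infty}\|\omega_0\|_{H^{5/2,a}}\lesssim\|\ip{x_1}^a\alpha\|_2\|\beta\|_{\dot H^{9/2}}.
\]
Fix $\alpha$ with $\int\alpha\neq0$. Since $|\xi_2|^{-1/2}\notin L^2$, we can choose $\beta$ with $\|\beta\|_{\dot H^{9/2}}$ small and $\beta^{(4)}(0)$ large.
\end{proof}

\subsection{Proof of Theorem \ref{thm:inflation}}
Take a solution $\omega$ from Lemma \ref{lem:deform} with $|D\Xi_{t_1}(0)|\ge4\kappa$. Since $\det D\Xi=1$, the inverse matrix has the same norm. So there are a unit vector $\mathbf e$ and a function $\chi\in C_c^\infty(\{|x|<1\})$ with $\|\chi\|_2=1$ such that
\[
|\nabla(\mathbf e\cdot\Xi_{t_1}^{-1})|\ge2\kappa\quad\text{on }\Xi_{t_1}(\operatorname{supp}\chi).
\]
For $n\gg1$ let $z_0=\e n^{-s-1}\mathbf e\cdot\nabla(\chi\sin(n\,\mathbf e\cdot x))$. Then $\limsup_n\|z_0\|_{H^{s,a}}\le C\e$, with $C$ independent of $\kappa$. Let $\wt\omega$ be the solution with data $\omega_0+z_0$.

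On $[0,t_1]$, the $L^2$ energy estimate gives $\|\wt u-u\|_2\lesssim n^{-s-1}$, with constants that depend on $\omega$ and $\chi$ but not on $n$. Put $z=z_0\circ\Xi_t^{-1}$ and $r=\wt\omega-\omega-z$. Then $r(0)=0$ and
\[
\partial_tr+\wt u\cdot\nabla r=L(\wt\omega-\omega)-(\wt u-u)\cdot\nabla(\omega+z).
\]
Since $\|L(\wt\omega-\omega)\|_2\le\|\wt u-u\|_2$ and $\|\nabla z\|_\infty\lesssim n^{1-s}$, we get
\[
\|r(t_1)\|_2\lesssim n^{-s-1}(1+n^{1-s})=o(n^{-s}).
\]
We have $\|z(t_1)\|_2=(2^{-1/2}+o(1))\e n^{-s}$. By non-stationary phase, the part of $z(t_1)$ at frequencies $|\xi|\le\kappa n$ is $o(n^{-s})$ in $L^2$. The part of $\omega(t_1)$ at frequencies $|\xi|\ge\kappa n$ is also $o(n^{-s})$. Hence $\|\wt\omega(t_1)\|_{H^s}\ge\e\kappa^s/2$ for large $n$, while $\|\wt\omega(0)\|_{H^{s,a}}\lesssim\e$. As $\e$ and $\kappa$ are arbitrary, the theorem follows. \qed

\section{Useful Lemmata}\label{sec:aux}
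In this section $T>0$ is arbitrary, $I_T=[T/2,T]$, and
\[
\|F\|_{Z_T}:=T^{1/2}\|F\|_{L^2(I_T\times\R^2)}\ge\|F\|_{L^1(I_T;L^2)}.
\]
Those estimates below which gain nothing from the localization of the data hold on any interval of length at most $T$. This covers the interval $[0,1]$ of the previous sections, for which $S\ge T$ always holds. We freely rescale linear solutions by $(t,x)\mapsto(t/N,Nx)$. We set $C_*=100$ and $c_*=(16C_*)^{-1}$.

\subsubsection*{Kernel Bounds and the Space $U$}
\begin{lemma}\label{lem:kernel}
Let $n$ be smooth and supported in $1/4\le|\xi|\le4$. The kernel $K_t$ of $e^{tL}n(D/N)$ satisfies $|K_t|\lesssim N^2\min(1,N/|t|)$. Unless $C_*^{-1}|t|N^{-2}<|x|<C_*|t|N^{-2}$, it also satisfies
\[
|K_t(x)|\lesssim_BN^2(1+N|x|+|t|/N)^{-B}\qquad\text{for all }B.
\]
\end{lemma}

\begin{proof}
Use stationary and non-stationary phase, with \eqref{eq:vel} and $\det\nabla^2\Lambda=-4|\xi|^{-6}$.
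\end{proof}

Thus, at distance $r\ge C_*|t|N^{-2}$ from the support of $h$, the wave $v=e^{tL}\wt P_Nh$ has size $O((Nr)^{-B})$ relative to $h$. If $h$ is supported in $|x|\le2SN^{-2}$ with $S\le T/(8C_*)$, and $t\in I_T$, then
\begin{equation}\label{eq:annulus}
|v(t,x)|\lesssim N(N/T)^B\|h\|_2\qquad\text{unless}\quad(4C_*)^{-1}TN^{-2}\le|x|\le2C_*TN^{-2}.
\end{equation}
By the $TT^*$ method and Schur's test, the first bound of the lemma also gives
\begin{equation}\label{eq:Strichartz}
\|v\|_{L^2([0,T];L^\infty)}\lesssim N^{3/2}\log^{1/2}(2+T/N)\|h\|_2.
\end{equation}

\begin{lemma}\label{lem:U}
We have $\sup_I\|h\|_2\le\|h\|_{U(I)}$. If $\sup_I\|h\|_2\le\mathsf A$ and $\|\partial_th\|_{L^1(I;L^2)}\le\mathsf B$, then
\[
\|h\|_{U(I)}\lesssim\mathsf A+(\mathsf{AB})^{1/2}.
\]
Suppose that a linear or bilinear expression, evaluated at each time $t$ separately, is bounded in an $L^2_t(I)$-based norm by the $L^2$ norms of time-independent inputs with prescribed supports. Then it obeys the same bound for time-dependent inputs with these supports, with their $U(I)$ norms on the right.
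\end{lemma}

\begin{proof}
The first claim holds for atoms. For the second, divide $I$ into $2^j$ intervals which carry equal shares of the variation. Let $h^j$ be the step function formed from the values of $h$ at their left endpoints. Then $\|h^j\|_U\le2^{j/2}\mathsf A$ and $\|h^{j+1}-h^j\|_U\le2^{-j/2}\mathsf B$. Sum the telescoping series, starting from $2^j\sim1+\mathsf B/\mathsf A$. For the last claim it suffices to treat atoms, and for these one adds the squares of the estimates over the common refinement of the partitions.
\end{proof}

\subsubsection*{Integration by Parts}
For $0<\theta\lesssim1$, let $\cS_\theta^\pm$ be the class of symbols $m(\xi,\eta)=n((\xi\pm\eta)/\theta,\eta)$, with $n$ in a bounded subset of $C_c^\infty$, which are supported where
\[
|\xi|\sim|\eta|\sim|\xi\mp\eta|\sim1,\qquad|\xi\pm\eta|\sim\theta.
\]
This class is invariant under the exchange of $\xi$ and $\eta$.

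\begin{lemma}\label{lem:symbols}
Let $m\in\cS_\theta^\pm$.

\emph{(i)} There is a kernel $k$ with $|k(y,z)|\lesssim\phi_\theta(y)\phi_1(z)$ such that
\[
\Pi_m(v_1,v_2)(x)=\iint k(y,z)\,v_1(x-y)\,v_2(x\mp y-z)\,dy\,dz.
\]

\emph{(ii)} Let $\sigma_+=1$ and $\sigma_-=\theta^{-1}$. For each $j\geq1$ there are $m_{\alpha\beta}\in\cS_\theta^\pm$ such that
\[
\Pi_m(e^{tL}g_1,e^{tL}g_2)=(\theta t)^{-j}\sum_{|\alpha|+|\beta|\le j}\sigma_\pm^{j-|\alpha|-|\beta|}\,\Pi_{m_{\alpha\beta}}(e^{tL}x^\alpha g_1,e^{tL}x^\beta g_2).
\]
\end{lemma}

\begin{proof}
Part (i) is Fourier inversion for $n$. For (ii), integrate by parts $j$ times in $\eta$, keeping $\xi+\eta$ fixed. The gradient of the phase is $t(\nabla\Lambda(\xi)-\nabla\Lambda(\eta))$. By \eqref{eq:vel}, it equals $\theta t$ times a smooth function of $((\xi\pm\eta)/\theta,\eta)$ of size $\sim1$. A derivative falling on a function of these variables costs $\sigma_\pm$.
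\end{proof}

\subsubsection*{Local Constancy of the Density}
Let $\|g\|_{(R)}:=\sum_{|\alpha|\le2}\|(x/R)^\alpha g\|_2$. If $R\gtrsim1/N$ and $h$ is supported in $|x|\lesssim R$, then $\|(x/R)^\alpha\wt P_Nh\|_2\lesssim_\alpha\|h\|_2$ for every $\alpha$. By a \emph{small disc at frequency $N$} we mean a disc with center $\xi_0$, $|\xi_0|\sim N$, and radius at most $|\xi_0|/10$.

\begin{lemma}\label{lem:const}
Let $\hat g$ be supported in a small disc at frequency $N$. Let $R\gtrsim1/N$ and $\rho=\min(1,RN^2/T)$. For $t\in I_T$ we have the pointwise bound
\[
|e^{tL}g|^2\lesssim\sum_{|\alpha|\le2}k*|e^{tL}(x/R)^\alpha g|^2,\qquad k:=\sum_{\theta=\rho2^j\le1,\ j\ge0}(\rho/\theta)^2\phi_{\theta N}.
\]
If $\rho=1$, the bound holds for all $t$, and only $\alpha=0$ is needed.
\end{lemma}

\begin{proof}
Let $N=1$ and $v=e^{tL}g$. The case $\rho=1$ follows as in \eqref{eq:star}. Otherwise, make a Littlewood--Paley decomposition of $|v|^2$. The part at frequencies $\lesssim\rho$ is bounded by $\phi_\rho*|v|^2$. The part at frequency $\theta\in(\rho,C)$ has the form $\Pi_m(e^{tL}g,e^{tL}\bar g)$ with $m\in\cS_\theta^+$. Lemma \ref{lem:symbols}(ii) with $j=2$ gains the factor $(R/\theta T)^2=(\rho/\theta)^2$. We conclude with Lemma \ref{lem:symbols}(i) and $\phi_\theta*\phi_1\lesssim\phi_\theta$.
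\end{proof}

\begin{lemma}\label{lem:curve}
Let $h$ be supported in $|x|\le2SN^{-2}$ with $S\ge N$, and let $|\dot Y|\le c_*N^{-2}$ on $I_T$. Then $v=e^{tL}\wt P_Nh$ satisfies
\[
T^{1/2}\|v^*(t,Y(t))\|_{L^2(I_T)}\lesssim N^{3/2}\min(S,T)^{1/2}\|h\|_2.
\]
\end{lemma}

\begin{proof}
Let $N=1$ and $r\ge1$, and let $\mathbf 1_t$ be the indicator function of the disc $B(Y(t),r)$. By Lemma \ref{lem:kernel}, the operator $\mathbf 1_te^{(t-t')L}\wt P_1^2\mathbf 1_{t'}$ has norm $O(\ip{(t-t')/r}^{-2})$ on $L^2$. The $TT^*$ method gives $\int\|\mathbf 1_te^{tL}g\|_2^2\,dt\lesssim r\|g\|_2^2$ for $g$ of frequency $1$. Hence, for $\theta\le1$,
\[
\int(\phi_\theta*|e^{tL}g|^2)(Y(t))\,dt\lesssim\theta\|g\|_2^2.
\]
Split $\wt P_1h$ into $O(1)$ pieces with Fourier support in small discs, and apply Lemma \ref{lem:const}. The claim follows from $\phi_1*k\lesssim k$ and $\sum_\theta(\rho/\theta)^2\theta\lesssim\rho$.
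\end{proof}

\subsubsection*{Bilinear Estimates}
\begin{lemma}\label{lem:product}
\emph{(i)} Let $\hat g_i$ be supported in a disc $D_i$, where $D_1$ is a small disc at frequency $N$. Suppose that $|\mathbf e\cdot(\nabla\Lambda(\xi)-\nabla\Lambda(\eta))|\ge V$ on $D_1\times D_2$ for some unit vector $\mathbf e$. Then $v_i=e^{tL}g_i$ satisfy, for $R\gtrsim1/N$,
\[
\|v_1v_2\|_{Z_T}^2\lesssim V^{-1}N\min\big(T\|g_1\|_2^2,\ RN^2\|g_1\|_{(R)}^2\big)\|g_2\|_2^2.
\]

\emph{(ii)} Let $v_1=e^{tL}\wt P_\mu h_1$ and $v_2=e^{tL}\wt P_Nh_2$ with $\mu\ll N$, and let $h_2$ be supported in $|x|\le2S_2N^{-2}$ with $S_2\ge N$. Then
\[
\|\cB(v_1,v_2)\|_{Z_T}\lesssim N\min(\mu T,NS_2)^{1/2}\|h_1\|_2\|h_2\|_2.
\]
\end{lemma}

\begin{proof}
(i) Use coordinates in which $\mathbf e=(1,0)$. For fixed $\xi_2,\eta_2$, the map $(\xi_1,\eta_1)\mapsto(\xi_1+\eta_1,\Lambda(\xi)+\Lambda(\eta))$ is injective on $D_1\times D_2$, by convexity, and its Jacobian is at least $V$. Plancherel's theorem gives, for every $z\in\R$,
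\[
\int|v_1(t,x_1,x_2)|^2|v_2(t,x_1+z,y_2)|^2\,dt\,dx_1\,dx_2\,dy_2\lesssim V^{-1}\|g_1\|_2^2\|g_2\|_2^2.
\]
Now apply Lemma \ref{lem:const} to $v_1$, and use $\int\sup_{z_2}k(z_1,z_2)\,dz_1\lesssim\rho N$. The choice $\rho=1$ gives the first entry of the minimum.

(ii) Split each wave into $O(1)$ pieces with Fourier support in sufficiently small discs. By \eqref{eq:vel}, part (i) applies to each pair with $V\sim\mu^{-2}$, and either wave may play the role of the first one. The multipliers in $\cB$ contribute a factor $N/\mu$.
\end{proof}

\begin{lemma}\label{lem:null}
Let $m\in\cS_\theta^\pm$ and $v_i=e^{tL}\wt P_{N_i}h_i$ with $N_i\sim1$. Let $h_i$ be supported in $|x|\lesssim R_i$, where $1\lesssim R_1\le R_2$, and assume $\|h_i\|_2\le1$. If the sign is $+$, or if $R_2\gtrsim\min(\theta^{-1},\theta T)$, then
\[
\|\Pi_m(v_1,v_2)\|_{Z_T}\lesssim\theta^{-1/2}\min(R_1,T)^{1/2}\min\Big(1,\frac{R_2}{\theta T}\Big)^2.
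\]
In the remaining case
\[
\|\Pi_m(v_1,v_2)\|_{Z_T}\lesssim R_1\min\Big(1,\frac1{\theta^2T}\Big)^4.
\]
\end{lemma}

\begin{proof}
Let $g_1,g_2$ have frequencies $\sim1$, and let $Q$ be the $Z_T$ norm of $\Pi_m(e^{tL}g_1,e^{tL}g_2)$. If $R_1\le T$, then Lemmas \ref{lem:symbols}(i) and \ref{lem:kernel} give
\begin{equation}\label{eq:base1}
Q\lesssim\|g_1\|_1\|g_2\|_2\lesssim R_1\|g_1\|_{(R_1)}\|g_2\|_2.
\end{equation}
We claim that in all cases
\begin{equation}\label{eq:base2}
Q\lesssim\theta^{-1/2}\min(R_1,T)^{1/2}\|g_1\|_{(R_1)}\|g_2\|_2.
\end{equation}
For $R_1\le\min(T,\theta^{-1})$ this follows from \eqref{eq:base1}.

Otherwise, decompose $g_i=\sum_Dg_{i,D}$ by a smooth partition of unity in frequency, subordinate to discs $D$ of radius $c\theta$ with $c$ small. Each disc interacts with $O(1)$ others. By \eqref{eq:vel}, each interacting pair satisfies the hypothesis of Lemma \ref{lem:product}(i) with $V\sim\theta$. That estimate is unaffected by translations of the second wave. So by Lemma \ref{lem:symbols}(i) it also holds for $\Pi_m$. We sum over the discs by the Cauchy--Schwarz inequality. If $R_1\ge T$ only the $L^2$ norms are needed. If $R_1\ge\theta^{-1}$ we use $\sum_D\|g_{1,D}\|_{(R_1)}^2\lesssim\|g_1\|_{(R_1)}^2$, which follows from the Leibniz rule in frequency. This proves \eqref{eq:base2}.

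Finally, Lemma \ref{lem:symbols}(ii) allows us to multiply \eqref{eq:base1} and \eqref{eq:base2} by $((R_2+\sigma_\pm)/\theta T)^j$, for any $j$. The only cost is that $g_i=\wt P_{N_i}h_i$ is replaced by $(x/R_i)^\alpha g_i$, which is harmless. Use \eqref{eq:base2} with $j=0$ or $j=2$ for the first bound, and \eqref{eq:base1} with $j=0$ or $j=4$ for the second.
\end{proof}

\subsubsection*{Finiteness of the Weighted Norm}
\begin{lemma}\label{lem:local}
If $\hat\omega_0\in C_c^\infty(\R^2\setminus\{0\})$, then $\partial_tf\in L^\infty_{\rm loc}(\R;X)$.
\end{lemma}

\begin{proof}
We work on a bounded time interval, on which $u$ is bounded in every $H^k$. Let $W=\min(\ip x^{3/4},\lambda)$; all constants will be independent of $\lambda$. The operator $P_{>1}\mathbb Pe^{tL}$ is a multiplier of order zero whose kernel decays rapidly, so it is bounded on $L^2(W^2dx)$. For $N\le1$, the kernel $k$ of $P_N\mathbb Pe^{tL}\nabla$ satisfies $\|\ip x^{3/4}k\|_2\lesssim N^{1/2}$, by Lemma \ref{lem:kernel}. Duhamel's formula for $u$ and Young's inequality give
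\[
\|Wu(t)\|_2\lesssim1+\int_0^t(\|\nabla u\|_\infty+\|u\|_2)\|Wu\|_2\,dt'.
\]
Hence $\ip x^{3/4}u$ is bounded in $L^2$. Since $a/2<3/4$, interpolation shows that $\ip x^a\partial^\alpha(u\otimes u)$ is bounded in $L^1$ for every $\alpha$.

Now $e^{tL}\partial_tf$ is a combination of second derivatives of $u\otimes u$. By Lemma \ref{lem:kernel} and Young's inequality, $\|\ip x^aP_N\partial_tf\|_2$ is $O(N^{3-2a})$ for $N\le1$, and $O(N^{-B})$ for $N\ge1$. This implies the claim.
\end{proof}

\end{document}
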